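\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[aligntableaux=center]{ytableau}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\setlist[enumerate]{label=(\roman*),leftmargin=*,itemsep=2pt}

\newcommand{\boldit}[1]{\textbf{\textit{#1}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SF}[1]{\mathcal{B}_{#1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\rw}[1]{\mathsf{r}(#1)}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}[1]{\underline{N}_{#1}}
\newcommand{\sE}{\mathsf{E}}
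\newcommand{\sF}{\mathsf{F}}
\newcommand{\sU}{\mathsf{U}}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\SYT}{SYT}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rev}{rev}

\title[Smooth components of Springer fibers]{Kempe tableaux and smooth components of Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which irreducible components of type $A$ Springer fibers are smooth, for every Jordan type. They are indexed by the standard tableaux whose lattice words satisfy an elementary condition on noncrossing matchings, which we call \emph{Kempe tableaux}. We also prove analogues of the theorems of Kazhdan--Lusztig and Deodhar on Schubert varieties: a component is smooth if and only if it is rationally smooth, if and only if the associated parabolic Kazhdan--Lusztig polynomials take only the values $0$ and $1$ at $q=1$. For every smooth component we find the torus-fixed points, the Betti numbers, and the class in the Schubert basis, and we show that this class is a Kazhdan--Lusztig basis vector. The main tool is an extension theorem for torus-invariant Lagrangian subvarieties which needs no normality or Cohen--Macaulay hypothesis.
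\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec_intro}

\noindent Let $\lambda=(\lambda_1,\dots,\lambda_m)$ be a partition of $n$, and let $N$ be the nilpotent Jordan matrix with blocks of sizes $\lambda_1,\dots,\lambda_m$. The \boldit{Springer fiber} $\SF{\lambda}\subseteq\Fl_n(\C)$ consists of the complete flags $F_\bullet$ with $N(F_j)\subseteq F_{j-1}$ for all $j$. It has one irreducible component $\SF{\sigma}$ for each standard tableau $\sigma\in\SYT(\lambda)$, and all of them have dimension $d:=\sum_a(a-1)\lambda_a$ \cite{Spa76}. Vargas \cite{Var79} and Spaltenstein \cite{Spa82} discovered that a component can be singular, which raised the following question:
\begin{equation}\label{question}
\text{\emph{For which standard tableaux $\sigma$ is the component $\SF{\sigma}$ smooth?}}
\end{equation}

All components are smooth when $\lambda$ is a hook \cite{Var79} or has two rows \cite{Fun03}, and Fresse and Melnikov \cite{FM10} found every shape with this property. They also answered \eqref{question} for two columns \cite{FM11}, a case recently revisited by Cummings \cite{Cum26} using webs. For arbitrary shapes, families of smooth components were found by Pagnon and Ressayre \cite{PR06}, Fresse \cite{Fre11}, and Graham and Zierau \cite{GZ11}. Karp and Precup \cite{KP25} classified the components which are Richardson varieties, and proved that they are smooth by applying Deodhar's criterion for Schubert varieties. No comparable criterion has been available for the components themselves (cf.\ \cite[Section 1]{PS12}). In this paper we supply one, and so answer \eqref{question} for all tableaux.

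A \boldit{word of content $\lambda$} is a sequence $p=p_1\cdots p_n$ in which each letter $a$ occurs $\lambda_a$ times. An example is the \boldit{lattice word} $\rw{\sigma}$, whose $j$th letter is the row of $\sigma$ containing $j$. We always compare words lexicographically. For letters $a<b$, an \boldit{$ab$-matching} of $p$ is a set of $\lambda_b$ disjoint noncrossing arcs, each joining an $a$ and a $b$ in either order, such that no unmatched $a$ lies under an arc. By interchanging the two ends of any subset of the arcs we obtain a set of $2^{\lambda_b}$ words, which we call an \boldit{$ab$-cube}. The smallest word of a cube has $a$ at the left end of every arc, and we recover the matching from it by reading $a$ and $b$ as left and right parentheses.

\begin{defn}\label{defn_kempe}
Let $\K$ be a nonempty set of words of content $\lambda$, together with a partition of $\K$ into $ab$-cubes for each pair $a<b$. Each $p\in\K$ then carries one matching for each pair, with $d$ arcs in total. Let $\kappa_{ce}(p)$ be the number of these arcs with left end $c$ and right end $e$. We call $\K$ a \boldit{Kempe system} if it is \boldit{balanced}: on each of its $ab$-cubes,
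\begin{equation}\label{balance}
\kappa_{ca}+\kappa_{cb}\quad\text{and}\quad\kappa_{ce}\quad\text{are constant, for all }c,e\notin\{a,b\}.
\end{equation}
We call $\sigma$ a \boldit{Kempe tableau} if $\rw{\sigma}$ is the smallest word of a Kempe system.
\end{defn}

The name comes from the Kempe chains of graph coloring, along which two colors may be interchanged. No search is needed to check the definition, because a greedy procedure builds the only relevant candidate for $\K$ (Proposition \ref{test}).

\begin{eg}\label{eg_intro}
Consider the tableaux
\[
\sigma=\;\begin{ytableau}1&3\\2\\4\end{ytableau}\qquad\text{and}\qquad
\sigma'=\;\begin{ytableau}1&3\\2&5\\4\\6\end{ytableau}\;,
\]
with lattice words $1213$ and $121324$. The first is Kempe, as shown by the following system:
\[
\begin{array}{lllll}
12\text{-cubes:}&\{1213,2113\},&\{1231,2131\},&\{1312,1321\},&\{3112,3121\};\\
13\text{-cubes:}&\{1213,1231\},&\{2113,2131\},&\{1312,3112\},&\{1321,3121\};\\
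23\text{-cubes:}&\{1213,1312\},&\{1231,1321\},&\{2113,3112\},&\{2131,3121\}.
\end{array}
\]
The second, which is Vargas's example, is not. A Kempe system with smallest word $121324$ would contain the interchanges
\[
121324\xrightarrow{34}121423\xrightarrow{23}121432\xrightarrow{13}123412
\xleftarrow{24}123214\xleftarrow{12}123124\xleftarrow{13}121324,
\]
since at each step the matching is either unique or the only one which creates no word smaller than $121324$. Hence $\kappa_{42}(123412)=1$. But $\kappa_{42}(121432)=0$, as otherwise the system would contain $121234$. This violates \eqref{balance} on the $13$-cube $\{121432,123412\}$.
\end{eg}

Let $S_n^\lambda$ be the set of minimal-length representatives of the cosets $S_\lambda\backslash S_n$, and let $w_\sigma\in S_n^\lambda$ index the Schubert cell which meets $\SF{\sigma}$ densely (see Section \ref{sec_words}). For $v,w\in S_n^\lambda$, let $n_{v,w}(q)$ be the antispherical Kazhdan--Lusztig polynomial \cite{Deo87,Soe97}. It has nonnegative coefficients, and in terms of ordinary Kazhdan--Lusztig polynomials we have
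\[
n_{v,w}(1)=\sum_{z\in S_\lambda}\sgn(z)P_{zv,w}(1).
\]
Finally, let $T=(\C^\times)^m$ act on $\SF{\lambda}$ by scaling the Jordan blocks, and let $T_{ab}\subseteq T$ be the subtorus $t_a=t_b$. Our main result is the following:

\begin{thm}\label{intro_main}
Let $\sigma\in\SYT(\lambda)$. Then the following are equivalent.
\begin{enumerate}
\item\label{m1} The component $\SF{\sigma}$ is smooth.
\item\label{m2} The tableau $\sigma$ is a Kempe tableau.
\item\label{m3} We have $n_{v,w_\sigma}(1)\le 1$ for all $v\in S_n^\lambda$.
\item\label{m4} The component $\SF{\sigma}$ is rationally smooth.
\item\label{m5} For all $a<b$, the irreducible components of the fixed locus $\SF{\sigma}^{T_{ab}}$ are pairwise disjoint.
\end{enumerate}
\end{thm}

Below, \ref{m1} $\Leftrightarrow$ \ref{m2} is Theorem \ref{main_kempe}, \ref{m1} $\Leftrightarrow$ \ref{m4} $\Leftrightarrow$ \ref{m5} is Theorem \ref{main_rational}, and \ref{m1} $\Leftrightarrow$ \ref{m3} is Theorem \ref{main_KL}. For comparison, a Schubert variety $X_w$ is rationally smooth if and only if $P_{v,w}(1)\le1$ for all $v$ \cite{KL79}, and in type $A$ it is then smooth \cite{Deo85}. In the language of category $\mathcal{O}$, condition \ref{m3} says that the simple module $L(w_\sigma\cdot0)$ occurs at most once in each parabolic Verma module of type $\lambda$.

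The Kempe system also describes the component. Call a Kempe system \boldit{connected} if any two of its words are joined by a chain of its cubes. Call an arc \boldit{reversed} if its left letter is the larger one, and let $\rev(p):=\sum_{c>e}\kappa_{ce}(p)$ count the reversed arcs of $p$.

\begin{thm}[Theorems \ref{main_kempe} and \ref{main_KL} and Corollary \ref{classes} below]\label{intro_classes}
There is a bijection $\SF{\sigma}\mapsto\K_\sigma$ from the smooth components of $\SF{\lambda}$ to the connected Kempe systems of content $\lambda$, with the following properties.
\begin{enumerate}
\item The words of $\K_\sigma$ index the $T$-fixed points of $\SF{\sigma}$.
\item If $v\in S_n^\lambda$ corresponds to the word $p$, then $n_{v,w_\sigma}(q)$ is $q^{\rev(p)}$ for $p\in\K_\sigma$ and $0$ otherwise.
\item The Poincar\'e polynomial of $\SF{\sigma}$ is $\sum_{p\in\K_\sigma}t^{2\rev(p)}$.
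\item For $\ell(w)=d$, the coefficient of the Schubert class $[X_w]$ in $[\SF{\sigma}]$ is
\begin{equation}\label{schubert}
\frac{1}{\prod_{a}\big((a-1)!\big)^{\lambda_a}}\sum_{p\in\K_\sigma}(-1)^{\rev(p)}\,\mathfrak{S}_w(p_n,\dots,p_1),
\end{equation}
where $\mathfrak{S}_w$ is the Schubert polynomial.
\end{enumerate}
\end{thm}

Formula \eqref{schubert} gives an answer, with signs, to Springer's problem \cite[Section 10]{KP25} for all smooth components. Spink and Tewari found rules without signs for the components equal to Richardson varieties \cite{ST25} and for two-row shapes \cite{ST26}.

The difficult direction of Theorem \ref{intro_main} is to deduce smoothness, since neither the equations of $\SF{\sigma}$ nor its fixed points are known in advance. We first realize a Kempe system as a linear combination of components, and then study the first singular fixed point of its support. There we take limits of tangent spaces along invariant curves. This idea is due to Peterson, and was developed by Carrell and Kuttler \cite{CK03} for attractive fixed points of Cohen--Macaulay varieties. We have neither hypothesis at our disposal, and instead we use the fact that Springer fibers are Lagrangian (Proposition \ref{extension}).

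\subsection*{Outline}
Section \ref{sec_background} fixes notation. In Section \ref{sec_kempe} we attach a Kempe system to a smooth component, and in Section \ref{sec_loc} we attach a cycle to a Kempe system. Section \ref{sec_local} contains the local analysis, which we apply in Section \ref{sec_smooth}. Section \ref{sec_KL} proves the Kazhdan--Lusztig characterization. Section \ref{sec_classes} treats cohomology classes and lists open problems.

\section{Notation and background}\label{sec_background}

\noindent We label components as in \cite{KP25}. That is, $\SF{\sigma}$ is the closure of the set of $F_\bullet\in\SF{\lambda}$ such that, for each $j$, the Jordan type of $N$ on $\C^n/F_{n-j}$ is the shape formed by the entries $1,\dots,j$ of $\sigma$.

\subsection{Words and fixed points}\label{sec_words}
Let $\eps_1,\dots,\eps_m$ be the coordinate characters of $T$. The \boldit{roots} are the characters $\eps_c-\eps_e$ with $c\neq e$. We call such a root \boldit{positive} if $c>e$, that is, if it is positive on the cocharacter
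\[
\nu(s):=(s,s^2,\dots,s^m).
\]
For $\alpha=\pm(\eps_a-\eps_b)$ with $a<b$, we write $T_\alpha:=T_{ab}$ and $d_\alpha:=\lambda_b$, and we call $ab$-cubes \boldit{$\alpha$-cubes}. For $\beta=\eps_c-\eps_e$ we write $\kappa_\beta:=\kappa_{ce}$. Since $\kappa_\beta+\kappa_{-\beta}=d_\beta$, condition \eqref{balance} is equivalent to the following:
\begin{equation}\label{balance2}
\parbox{0.82\textwidth}{\centering the $T$-module with weight multiplicities $\kappa_\beta(p)$ has the same restriction to $T_\alpha$ for all words $p$ in a given $\alpha$-cube of $\K$.}
\end{equation}

A $T$-fixed flag in $\SF{\lambda}$ is a shuffle of the unique $N$-stable flags of the Jordan blocks. We identify it with the word $p$ of content $\lambda$ such that $F_{n+1-j}/F_{n-j}$ comes from block $p_j$. These flags are also the permutation flags $\dot wB$ with $w\in S_n^\lambda$, so words of content $\lambda$ correspond to elements of $S_n^\lambda$. If $v<w$ in Bruhat order, then the word of $v$ is larger than the word of $w$, by the tableau criterion. Let $w_\sigma$ correspond to $\rw{\sigma}$, and let $\mathring X_w=B\dot wB/B$ denote a Schubert cell. By Pagnon and Ressayre \cite{PR06} (see \cite[Section 7.2]{KP25}),
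\begin{equation}\label{dense}
\SF{\lambda}\cap\mathring X_{w_\sigma}\text{ is a dense subset of }\SF{\sigma}.
\end{equation}
In particular, $\rw{\sigma}$ is the smallest fixed point of $\SF{\sigma}$.

Let $F\in\SF{\lambda}\cap\mathring X_w$. Then $\lim_{s\to\infty}\nu(s)F$ is a fixed point of $\SF{\lambda}$ lying in $\mathring X_w$, so it equals $\dot wB$. The limit as $s\to0$ lies in the closure of $\mathring X_w$. It lies in the cell itself only if $F$ is fixed, since the cell contains no complete curve. Hence
\begin{equation}\label{flow}
\lim_{s\to\infty}\nu(s)F\text{ is a smaller word than }\lim_{s\to0}\nu(s)F\quad\text{for all }F\in\SF{\lambda}\setminus\SF{\lambda}^T.
\end{equation}

\subsection{The Slodowy variety}
Complete $N$ to an $\mathfrak{sl}_2$-triple commuting with $T$, and let $M\subseteq T^*\Fl_n(\C)$ be the preimage of the associated Slodowy slice under the Springer resolution. Then $M$ is a smooth symplectic variety of dimension $2d$, the torus $T$ preserves the symplectic form, and the components of $\SF{\lambda}\subseteq M$ are Lagrangian \cite[Section 2.1]{Gin09}.

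Let $p\in\SF{\lambda}^T$. Since the slice is transverse to the orbit of $N$, in the representation ring of $T$ we have
\[
T_pM=T_p(T^*\Fl_n(\C))-[\mathfrak{gl}_n,N]=\mathfrak{z}(N)-n\cdot\mathbf{1},
\]
where $\mathfrak{z}(N)$ is the centralizer of $N$. Therefore
\begin{equation}\label{weights}
\text{the weights of $T_pM$ are the roots $\alpha$, with multiplicities $d_\alpha$.}
\end{equation}

\subsection{Equivariant multiplicities}\label{sec_mult}
We refer to \cite[Sections 2 and 4]{Bri97} and \cite{EG98} for the following facts. If a torus acts on a variety $X$, then the pushforward from the equivariant Chow group of the fixed locus to that of $X$ is an isomorphism once the nonzero characters are inverted. If $X$ is smooth, then $[X]$ corresponds to the inverse Euler class of the normal bundle of the fixed locus. In particular, a $T$-stable cycle $Z$ on $\SF{\lambda}$ can be written uniquely as $[Z]=\sum_pe_p(Z)[p]$, where $e_p(Z)$ is a rational function of $\eps_1,\dots,\eps_m$ of degree $-\dim Z$. For a subvariety $Z$, the function $e_p(Z)$ is zero if $p\notin Z$, is the inverse of the product of the tangent weights if $Z$ is smooth at $p$, and is nonzero if a cocharacter contracts a neighborhood of $p$ in $Z$ to $p$.

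\section{From smooth components to Kempe systems}\label{sec_kempe}

\noindent In this section we explain the geometric meaning of cubes, and deduce that smooth components give Kempe tableaux.

\begin{lem}\label{towers}
Let $\alpha$ be a root. The irreducible components of $\SF{\lambda}^{T_\alpha}$ are smooth of dimension $d_\alpha$, and $C\mapsto C^T$ is a bijection from these components to the $\alpha$-cubes. The tangent space $T_pC$ has one weight $\eps_c-\eps_e$ for each arc of the matching with left end $c$ and right end $e$ in $p$.
\end{lem}

\begin{proof}
Let $T_\alpha=T_{ab}$. A $T_{ab}$-fixed flag in $\SF{\lambda}$ is a shuffle of an $N$-stable flag in the sum of blocks $a$ and $b$ with the $N$-stable flags of the other blocks. Hence $\SF{\lambda}^{T_{ab}}$ is a disjoint union of copies of $\SF{(\lambda_a,\lambda_b)}$, one for each placement of the other letters, and we may assume that $m=2$.

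In this case we use the description of Fung \cite[Section 5]{Fun03} (see \cite[Sections 1--2]{SW12} for the fixed points). Each component is a tower of $\mathbb{P}^1$-bundles with one stage for each arc of a matching, and its fixed points form the corresponding cube. If the right end of an arc is in position $n+1-i$, then its stage consists of choosing the line $F_i/F_{i-1}$ in the plane $N^{-1}(F_{i-1})/F_{i-1}$. At a fixed point where the arc reads $ce$, the plane has weights $\eps_c,\eps_e$ and the line has weight $\eps_e$. This gives the tangent weight $\eps_c-\eps_e$.
\end{proof}

We call the components of $\SF{\lambda}^{T_\alpha}$ \boldit{$\alpha$-towers}. Let $\Lambda$ be a union of irreducible components of $\SF{\lambda}$. We say that a tower is \boldit{visible} in $\Lambda$ if it is contained in $\Lambda$ and contains a smooth point of $\Lambda$.

\begin{lem}\label{smooth_point}
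Let $x$ be a smooth point of $\Lambda$ fixed by $T_\alpha$. Then $\Lambda^{T_\alpha}$ coincides near $x$ with a single visible $\alpha$-tower.
\end{lem}

\begin{proof}
The fixed locus is smooth at $x$, with tangent space $(T_x\Lambda)^{T_\alpha}$. This space is Lagrangian in $(T_xM)^{T_\alpha}$. The latter has dimension $2d_\alpha$ by \eqref{weights}, because $x$ is connected in $M^{T_\alpha}$ to a $T$-fixed point. So $\Lambda^{T_\alpha}$ is smooth of dimension $d_\alpha$ at $x$, and Lemma \ref{towers} applies.
\end{proof}

\begin{prop}\label{smooth_to_kempe}
Suppose that $\SF{\sigma}$ is smooth. Then $\K_\sigma:=\SF{\sigma}^T$, with the cubes of the towers contained in $\SF{\sigma}$, is a connected Kempe system. Its smallest word is $\rw{\sigma}$, and this is its only word with no reversed arc. The weight $\beta$ has multiplicity $\kappa_\beta(p)$ in $T_p\SF{\sigma}$.
\end{prop}

\begin{proof}
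By Lemma \ref{smooth_point}, each $\SF{\sigma}^{T_\alpha}$ is a disjoint union of towers, so $\K_\sigma$ is partitioned into $\alpha$-cubes. The statement about weights follows from \eqref{weights} and Lemma \ref{towers}. The $T_\alpha$-module $T_x\SF{\sigma}$ is constant as $x$ moves in an $\alpha$-tower, which gives \eqref{balance2}. If $\rev(p)=0$, then all tangent weights at $p$ are negative, so an open subset of $\SF{\sigma}$ flows to $p$ as $s\to\infty$. Then $p=\rw{\sigma}$ by \eqref{dense}. Every other word has a reversed arc, and thus shares a cube with a smaller word. Hence $\K_\sigma$ is connected.
\end{proof}

\section{From Kempe systems to cycles}\label{sec_loc}

\noindent The goal of this section is Corollary \ref{kempe_cycle}, which represents a Kempe system by a combination of components. For a cube $Q$, define the formal sum of words
\begin{equation}\label{cube_vector}
[Q]:=\sum_{p\in Q}q^{\#\{\text{arcs of $Q$ which are reversed in $p$}\}}\,p,
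\end{equation}
and let $[Q]_{-1}$ be its value at $q=-1$. Distinct $\alpha$-cubes have distinct smallest words, so their vectors are linearly independent for every value of $q$.

Let $Z$ be a $\Q$-linear combination of the components of $\SF{\lambda}$. Its \boldit{support} is the union of the components with nonzero coefficient. Set
\[
D:=\prod_{a<b}(\eps_a-\eps_b)^{\lambda_b}\qquad\text{and}\qquad\loc(Z):=\sum_pD\,e_p(Z)\,p.
\]
This is an instance of the Lagrangian residue of Maulik and Okounkov \cite[Section 3.4]{MO19}. We prove the properties we need.

\begin{prop}\label{localization}
Let $Z$ have support $\Lambda$. Then $\loc(Z)$ has coefficients in $\Q$. For each root $\alpha$ we have
\[
\loc(Z)=\sum_Cm_C\,[C^T]_{-1}\qquad(m_C\in\Q),
\]
summed over the $\alpha$-towers $C\subseteq\Lambda$, and $m_C\neq0$ whenever $C$ is visible in $\Lambda$.
\end{prop}

\begin{proof}
We may take $\alpha=\eps_a-\eps_b$ with $a<b$. Let $Y\subseteq\Lambda$ be an irreducible $T$-stable subvariety which is not fixed by $T_\alpha$. The coordinates on a standard affine chart of $\Fl_n(\C)$ meeting $Y$ have weights which are roots or zero, so some coordinate $f$ of weight $\beta\neq0,\pm\alpha$ is nonzero on $Y$. Then $\pm\beta[Y]=[\operatorname{div}f]$ is a combination of classes of smaller $T$-stable subvarieties \cite[Theorem 2.1]{Bri97}. Iterating, we obtain
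\begin{equation}\label{expand}
[Z]=\sum_Yg_Y[Y]
\end{equation}
in the localized Chow group of $\Lambda$, where $Y$ runs over $T$-stable irreducible subvarieties of $\Lambda^{T_\alpha}$, and the denominator of $g_Y$ is a product of roots other than $\pm\alpha$. The same argument shows that $e_p(Y)\in\Q\alpha^{-\dim Y}$ for these $Y$, and $\dim Y\le d_\alpha$ with equality only for towers. Hence $e_p(Z)$ has poles only along roots, and $D\,e_p(Z)$ has no pole along $\alpha$. As $\alpha$ is arbitrary and $D\,e_p(Z)$ has degree zero, it is a constant. Setting $\alpha=0$ and using Lemma \ref{towers} gives the stated expansion, with
\[
m_C=\big(g_C\,D/\alpha^{d_\alpha}\big)\big|_{\alpha=0}.
\]
These coefficients lie in $\Q$ by the linear independence of the cube vectors.

Now suppose that $C$ is visible. Restrict \eqref{expand} to the torus $T_\alpha$ and to the smooth locus $O$ of $\Lambda$, and compare the coefficient of $[C\cap O]$ with the one given by the localization formula for $O$. We find that $g_C|_{\alpha=0}$ is the multiplicity of $Z$ along $C\cap O$, divided by the product of the $T_\alpha$-weights of the normal bundle of $C\cap O$ in $O$. This is nonzero.
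\end{proof}

\begin{cor}\label{kempe_cycle}
Let $\K$ be a Kempe system of content $\lambda$. Then there is a union $\Lambda$ of components of $\SF{\lambda}$ such that
\begin{enumerate}
\item\label{c1} the tower of every cube of $\K$ is contained in $\Lambda$; and
\item\label{c2} the cube of every tower visible in $\Lambda$ is a cube of $\K$.
\end{enumerate}
\end{cor}

\begin{proof}
Regard words as the standard basis of $(\Q^m)^{\otimes n}$. If $Q$ is an $ab$-cube, then $[Q]_{-1}$ is killed by the matrix unit in $\mathfrak{gl}_m$ which turns $b$ into $a$. By Proposition \ref{localization}, $\loc$ therefore takes values in the space of highest weight vectors of weight $\lambda$, which has dimension $|\SYT(\lambda)|$. By \eqref{dense} and Section \ref{sec_mult}, the smallest word occurring in $\loc(\SF{\sigma})$ is $\rw{\sigma}$. So the vectors $\loc(\SF{\sigma})$ form a basis of this space.

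On each $ab$-cube of $\K$, the function $\rev-\kappa_{ba}$ has constant parity. Indeed, by \eqref{balance} the only contributions which can vary are $\kappa_{ca}+\kappa_{bc}=\kappa_{ca}+\lambda_b-\kappa_{cb}$ for $a<c<b$, and these have constant parity. Hence for each root $\alpha$ we have
\[
\sum_{p\in\K}(-1)^{\rev(p)}p=\sum_Q\pm[Q]_{-1},
\]
summed over the $\alpha$-cubes $Q$ of $\K$. This is a highest weight vector, so it equals $\loc(Z)$ for some $Z$. Let $\Lambda$ be the support of $Z$, and compare the expansion above with Proposition \ref{localization}.
\end{proof}

\section{Lagrangian subvarieties near a fixed point}\label{sec_local}

\noindent In this section we prove our main technical result, Proposition \ref{extension}. Fix a union $\Lambda$ of components of $\SF{\lambda}$ and a point $p\in\Lambda^T$. Write
\[
V:=T_pM=\bigoplus_\beta V_\beta=V^+\oplus V^-,
\]
where $V^+$ and $V^-$ are the sums of the positive and negative weight spaces. Both are Lagrangian. Choose a Hermitian norm on $V$ for which the weight spaces are orthogonal. By the equivariant holomorphic Darboux theorem, we can identify a neighborhood of $p$ in $M$ with a ball $U\subseteq V$ centered at $0$, preserving the symplectic form and the action of the compact torus of $T$. The identification respects the vector fields of $\operatorname{Lie}(T)$, so the two actions of $T$ agree along paths which stay in $U$. When we compare a subset of $V$ with a subset of $M$, we implicitly intersect both with $U$.

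\subsection{Limits of tangent spaces}
The next lemma uses the fact that the roots are of type $A$.

\begin{lem}\label{linear}
Let $S$ be $T$ or some $T_\alpha$, and let $W\subseteq V$ be the weight space of a nonzero character $\chi$ of $S$. Let $A\subseteq M$ be a closed $S$-stable subvariety which is smooth at an $S$-fixed point $x\in U$. Then
\[
A\cap(x+W)=x+(T_xA\cap W).
\]
\end{lem}

\begin{proof}
By averaging over the compact torus of $S$, we may define $A$ near $x$ by eigenfunctions $f_i$ with linearly independent differentials. The character $\chi_i$ by which $f_i$ transforms is then an $S$-weight of $V$. If $f_i$ is nonzero on $x+W$, then it is homogeneous there of some degree $j\ge1$, and $\chi_i=j\chi$. The nonzero $S$-weights of $V$ form a root system of type $A$, so $j=1$. This proves the equality near $x$. It extends to $U$ because both sides are cones with vertex $x$.
\end{proof}

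Let $x\in\Lambda\cap V_\alpha$ be a nonzero smooth point of $\Lambda$. Following \cite{CK03}, define the \boldit{Peterson translate}
\[
\tau(x):=\lim_{s\to0}T_{sx}\Lambda\subseteq V.
\]
If $\gamma$ is a cocharacter with $\langle\alpha,\gamma\rangle=1$, then $T_{sx}\Lambda=\gamma(s)T_x\Lambda$. Hence the limit exists, and is stable under both $\gamma$ and $T_\alpha$. Thus $\tau(x)$ is a $T$-stable Lagrangian subspace, isomorphic to $T_x\Lambda$ as a $T_\alpha$-module.

\begin{lem}\label{peterson}
Every weight space $\tau(x)_\beta$ is contained in $\Lambda$. Moreover, $\tau(x)_\alpha\oplus\tau(x)_{-\alpha}=T_pC$, where $C$ is the visible $\alpha$-tower through $x$.
\end{lem}

\begin{proof}
The tower $C$ given by Lemma \ref{smooth_point} contains the points $sx$ and $0$, and $(T_{sx}\Lambda)^{T_\alpha}=T_{sx}C$. Since $C$ is smooth, we get the second statement. Then $\tau(x)_{\pm\alpha}\subseteq C$ by Lemma \ref{linear}. For $\beta\neq\pm\alpha$, let $W$ be the $T_\alpha$-weight space containing $V_\beta$. Lemma \ref{linear} gives $sx+(T_{sx}\Lambda\cap W)\subseteq\Lambda$. The spaces $T_{sx}\Lambda$ are graded by $T_\alpha$-weight, so letting $s\to0$ gives $\tau(x)\cap W\subseteq\Lambda$.
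\end{proof}

\subsection{Extension across the fixed point}
Let $R$ be a nonempty set of positive roots. We call $\alpha\in R$ \boldit{extremal} in $R$ if some cocharacter $\eta$ satisfies
\begin{equation}\label{extremal}
\langle\alpha,\eta\rangle=0\qquad\text{and}\qquad\langle\beta,\eta\rangle>0\text{ for all }\beta\in R\setminus\{\alpha\}.
\end{equation}
Extremal roots exist, because $R$ spans a pointed cone and no two of its elements are proportional. Taking $R$ to be the set of weights occurring in a nonzero vector $y\in V^+$, we see that
\begin{equation}\label{degenerate}
\text{$\eta(s)y$ tends to a nonzero weight vector as $s\to0$, for some cocharacter $\eta$.}
\end{equation}
The norm does not increase along this path.

Set $Y:=\Lambda\cap V^+$, and $Y_\beta:=\Lambda\cap V_\beta$ for $\beta$ positive. Holomorphic eigenfunctions on $V^+$ are polynomials, so $Y$ extends to a closed $T$-stable algebraic subvariety of $V^+$, which we also denote by $Y$.

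\begin{lem}\label{no_up}
If an irreducible component $\Lambda_1$ of the analytic germ $(\Lambda,0)$ meets $V^+$ only in $0$, then $\Lambda_1=V^-$.
\end{lem}

\begin{proof}
The projection $\Lambda_1\to V^-$ is finite, so each linear coordinate $f$ of $V^+$ satisfies an equation $f^j+a_1f^{j-1}+\dots+a_j=0$ on $\Lambda_1$, where the $a_i$ are functions on $V^-$. The germ $\Lambda_1$ is stable under the compact torus, so we may take the part of this equation which has the same $\nu$-degree as $f^j$. Since $f$ has positive degree and the terms of each $a_i$ have nonpositive degree, we get $f^j=0$. Thus $\Lambda_1\subseteq V^-$, and both have dimension $d$.
\end{proof}

\begin{prop}\label{extension}
Suppose that:
\begin{enumerate}
\item $\Lambda$ is smooth at every point of $Y\setminus\{0\}$;
\item each $Y_\beta$ is a linear subspace, and $L^+:=\bigoplus_\beta Y_\beta$ is nonzero; and
\item $\tau(x)\cap V^+=L^+$ for some nonzero $x\in Y_\alpha$, where $\alpha$ is extremal in $\{\beta\mid Y_\beta\neq0\}$.
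\end{enumerate}
Then the germ $(\Lambda,0)$ equals $\Lambda_0$ or $\Lambda_0\cup V^-$, where $\Lambda_0$ is a smooth Lagrangian germ containing $Y$.
\end{prop}

\begin{proof}
Let $k:=\dim L^+$, let $L^-\subseteq V^-$ be the annihilator of $L^+$, and set $L:=L^+\oplus L^-$. This is the only $T$-stable Lagrangian subspace with positive part $L^+$, so $\tau(x)=L$. Choose a $T$-stable Lagrangian complement $L'$ of $L$, and let $\pi:V\to L$ be the projection along $L'$. The symplectic form identifies $L'$ with the dual of $L$, and the annihilator of $L^+$ in $L'$ is $L'\cap V^+$.

\smallskip\noindent\emph{Step 1: $\dim Y\ge k$.}
Since $\tau(x)=L$ and $L'$ is $T$-stable, $T_x\Lambda$ is transverse to $L'$. Hence near $x$, the Lagrangian $\Lambda$ is the graph of $dG$ for a holomorphic function $G$ on $L$ with $G(x)=0$. This function is invariant under $T_\alpha$. By \eqref{extremal}, the Taylor series of $G|_{L^+}$ at $x$ involves only the coordinates of $Y_\alpha$. But $dG$ vanishes along $Y_\alpha\subseteq\Lambda\cap L$, so $G|_{L^+}=0$. Therefore at points of $L^+$ the differential $dG$ annihilates $L^+$. This means that the part of the graph over $L^+$ lies in $V^+$, and hence in $Y$.

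\smallskip\noindent\emph{Step 2: $\pi|_\Lambda$ is a local isomorphism at every point of $Y\setminus\{0\}$.}
The set $Y\cap L'$ contains no nonzero weight vector, so it is $\{0\}$ by \eqref{degenerate}. Since $\nu$ has positive weights on $V^+$, the map $\pi:Y\to L^+$ is finite. By Step 1, some irreducible component $Y_0$ of $Y$ has dimension $k$ and maps onto $L^+$. Let $x'\in Y_\beta$ be nonzero. Its fiber in $Y$ is finite and stable under the connected group $T_\beta$, so it lies in $Y_\beta$. Hence this fiber is $\{x'\}$, and $x'\in Y_0$.

It follows that $\dim(T_{sx'}\Lambda\cap V^+)\ge k$ for all small $s\ne0$, so $\dim(\tau(x')\cap V^+)\ge k$. On the other hand, $\tau(x')\cap V^+\subseteq L^+$ by Lemma \ref{peterson}. Thus $\tau(x')=L$, and $T_{x'}\Lambda$ is transverse to $L'$. The set of $y\in Y\setminus\{0\}$ where transversality fails is therefore closed, is $T$-stable, and contains no weight vector. By \eqref{degenerate} it is empty.

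\smallskip\noindent\emph{Step 3: $\pi:Y\to L^+$ is bijective.}
By Step 2, near each of its nonzero points $Y$ is contained in the $k$-dimensional manifold $\Lambda\cap\pi^{-1}(L^+)$. So near a nonzero point of $Y_0$, both $Y$ and $Y_0$ coincide with this manifold. Every irreducible component of $Y$ contains a nonzero weight vector, and all such vectors lie in $Y_0$. Hence $Y=Y_0$, and $Y\setminus\{0\}\to L^+\setminus\{0\}$ is a finite covering of a connected space. It has one sheet, because the fiber over $x$ is a single point.

\smallskip\noindent\emph{Step 4: construction of $\Lambda_0$.}
Let $y$ and $z$ be coordinates of pure weight on $L^+$ and $L^-$. By Steps 2 and 3, along $Y\setminus\{0\}$ the variety $\Lambda$ is the graph of an equivariant map
\[
\phi(y,z)=\sum_I\phi_I(y)z^I\in L',
\]
where each $\phi_I$ is holomorphic on a fixed punctured ball in $L^+$. We claim that every $\phi_I$ extends holomorphically to $0$. If $k\ge2$, this is Hartogs's theorem.

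If $k=1$, write $\ph_{}$ as $(\zeta,\xi)$, where $\zeta_i$ is the coordinate dual to $z_i$ and $\xi$ is dual to $y$. The coordinates $y$ and $\zeta_i$ have positive $\nu$-degree, and the $z_i$ have negative $\nu$-degree. So by equivariance, the Laurent expansion of $\zeta_i$ contains only positive powers of $y$. The Lagrangian condition gives
\[
\partial\xi/\partial z_i=\partial\zeta_i/\partial y,
\]
and $\xi(y,0)=0$ because $Y\subseteq V^+$. Hence $\xi$ contains no negative powers of $y$, which proves the claim.

On a small sphere $\|y\|=\epsilon$ we have Cauchy estimates $\|\phi_I\|\le K\rho^{-|I|}$, with $K$ and $\rho$ independent of $I$. By the maximum principle they also hold inside the sphere, so the series converges near $0\in L$. Its graph $\Lambda_0$ is a connected manifold of dimension $d$ which contains $Y$ near $0$ and has a nonempty open subset contained in $\Lambda$. Hence $\Lambda_0\subseteq\Lambda$.

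Finally, $\Lambda$ is smooth along $Y\setminus\{0\}\subseteq\Lambda_0$, so any other component of the germ $(\Lambda,0)$ meets $V^+$ only in $0$. Such a component equals $V^-$ by Lemma \ref{no_up}.
\end{proof}

\section{Smoothness}\label{sec_smooth}

\noindent We now prove all of Theorem \ref{intro_main} except for the equivalence with \ref{m3}.

\subsection{The first singular point}
If a union $\Lambda$ of components is singular, then its singular locus is projective and $T$-stable, and so contains a fixed point.

\begin{lem}\label{first_singular}
Let $p$ be the smallest word at which $\Lambda$ is singular, and adopt the notation of Section \ref{sec_local}. Suppose that for each root $\beta$, at most one visible $\beta$-tower contains $p$, and call it $C_\beta$ if it exists.
\begin{enumerate}
\item\label{f1} If $y\in Y\setminus\{0\}$, then $y$ and $\lim_{s\to\infty}\nu(s)y$ are smooth points of $\Lambda$.
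\item\label{f2} If $Y_\beta\neq0$, then $C_\beta$ exists and $Y_\beta=(T_pC_\beta)_\beta$.
\item\label{f3} The set $R:=\{\beta\mid Y_\beta\neq0\}$ is nonempty. If $\alpha$ is extremal in $R$ and $x\in Y_\alpha$ is nonzero, then $\tau(x)_\beta\subsetneq Y_\beta$ for some $\beta\in R\setminus\{\alpha\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Proof of \ref{f1}: The limit is smaller than $p$ by \eqref{flow}, so it is a smooth point. Then so is $y$, since the smooth locus is open and $T$-stable.

Proof of \ref{f2}: By part \ref{f1} and Lemma \ref{smooth_point}, each nonzero point of $Y_\beta$ lies in a visible $\beta$-tower, and this tower contains $p$. So $Y_\beta=C_\beta\cap V_\beta$, and we apply Lemma \ref{linear}.

Proof of \ref{f3}: If $R$ is empty, then $Y=\{0\}$ by \eqref{degenerate}. Then $\Lambda$ is smooth at $p$ by Lemma \ref{no_up}, a contradiction.

By Lemma \ref{peterson}, we have $\tau(x)_\beta\subseteq Y_\beta$ for all positive $\beta$, with equality for $\beta=\alpha$. Suppose that equality always holds. Then Proposition \ref{extension} applies, and since $p$ is singular we have $\Lambda=\Lambda_0\cup V^-$ near $p$. The subspace $V_{-\alpha}\subseteq\Lambda^{T_\alpha}$ has dimension $d_\alpha$, so it is an open subset of an $\alpha$-tower $C'\subseteq\Lambda$. The Lagrangian $T_0\Lambda_0$ contains $Y_\alpha\neq0$, so it does not contain $V_{-\alpha}$. Hence $C'$ has points near $p$ outside $\Lambda_0$, and these are smooth points of $\Lambda$. Thus $C'$ is visible, and $C'\neq C_\alpha$ because $x\notin V_{-\alpha}$. This contradicts our hypothesis.
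\end{proof}

\subsection{Main geometric results}

\begin{thm}\label{main_kempe}
The map $\SF{\sigma}\mapsto\K_\sigma$ is a bijection from the smooth components of $\SF{\lambda}$ to the connected Kempe systems of content $\lambda$. The component $\SF{\sigma}$ is smooth if and only if $\sigma$ is a Kempe tableau.
\end{thm}

\begin{proof}
Let $\K$ be a Kempe system, and let $\Lambda$ be as in Corollary \ref{kempe_cycle}. We claim that $\Lambda$ is smooth. Suppose not, and let $p$ be its smallest singular word. The $\beta$-cubes of $\K$ are disjoint, so Corollary \ref{kempe_cycle}\ref{c2} shows that Lemma \ref{first_singular} applies. Take $R$, $\alpha$, and $x$ as in that lemma. Since $p\in C_\alpha$, we have $p\in\K$. Moreover,
\begin{equation}\label{dimY}
\dim Y_\beta=\kappa_\beta(p)\quad\text{for all positive }\beta.
\end{equation}
For $\beta\in R$, this holds by Lemma \ref{first_singular}\ref{f2}. For $\beta\notin R$, the tower of the $\beta$-cube of $\K$ through $p$ lies in $\Lambda$ by Corollary \ref{kempe_cycle}\ref{c1}, so $\kappa_\beta(p)=0$ by Lemma \ref{linear}.

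Let $p':=\lim_{s\to\infty}\nu(s)x$. It is a smooth point of $\Lambda$ lying in $C_\alpha$, so $p$ and $p'$ belong to the same $\alpha$-cube of $\K$. By Lemma \ref{smooth_point} and Corollary \ref{kempe_cycle}\ref{c2}, the weight multiplicities of $T_{p'}\Lambda$ are $\kappa_\beta(p')$. The curve from $x$ to $p'$ is fixed by $T_\alpha$ and lies in the smooth locus, so $\tau(x)\cong T_x\Lambda\cong T_{p'}\Lambda$ as $T_\alpha$-modules. For each root $\beta$, set
\[
\delta_\beta:=\kappa_\beta(p)-\dim\tau(x)_\beta.
\]
Let $\eta$ be as in \eqref{extremal}, so that $\eta$ takes values in $T_\alpha$. The balance condition \eqref{balance2} gives $\sum_\beta\delta_\beta\langle\beta,\eta\rangle=0$. Since $\tau(x)$ is Lagrangian, we have $\delta_{-\beta}=-\delta_\beta$. Using \eqref{dimY} and the inclusions $\tau(x)_\beta\subseteq Y_\beta$, we obtain
\[
\sum_{\beta\in R\setminus\{\alpha\}}\big(\dim Y_\beta-\dim\tau(x)_\beta\big)\langle\beta,\eta\rangle=0.
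\]
Every term is nonnegative, and one is positive by Lemma \ref{first_singular}\ref{f3}. This contradiction proves the claim.

Therefore $\Lambda$ is a disjoint union of smooth components, and every tower contained in $\Lambda$ is visible. By Corollary \ref{kempe_cycle}, $\K$ is the disjoint union of the systems $\K_\sigma$ for $\SF{\sigma}\subseteq\Lambda$. Both statements now follow from Proposition \ref{smooth_to_kempe}.
\end{proof}

\begin{thm}\label{main_rational}
Conditions \ref{m1}, \ref{m4}, and \ref{m5} of Theorem \ref{intro_main} are equivalent.
\end{thm}

\begin{proof}
Clearly \ref{m1} implies \ref{m4}. The fixed locus of a torus in a rationally smooth variety is rationally smooth, and each point of a rationally smooth variety lies on only one irreducible component \cite[Theorem 1.1 and Proposition A1]{Bri99}. So \ref{m4} implies \ref{m5}.

Now suppose that \ref{m5} holds but $\Lambda=\SF{\sigma}$ is singular. Towers contained in $\Lambda$ are irreducible components of the corresponding fixed loci, so Lemma \ref{first_singular} applies. It gives a root $\beta$ with $\tau(x)_\beta\subsetneq(T_pC_\beta)_\beta$. Both $\tau(x)_\beta\oplus\tau(x)_{-\beta}$ and $T_pC_\beta$ have dimension $d_\beta$, so $\tau(x)_{-\beta}\not\subseteq T_pC_\beta$. But $\tau(x)_{-\beta}\subseteq\Lambda^{T_\beta}$ by Lemma \ref{peterson}. Hence $\Lambda^{T_\beta}$ has a second irreducible component through $p$, a contradiction.
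\end{proof}

\subsection{Recognizing Kempe tableaux}
Consider the following procedure. Start with the set $\{\rw{\sigma}\}$ and no cubes. As long as some word of the set lies in no chosen $ab$-cube for some $a<b$, take the smallest such word $p$. If $p$ is not the smallest word of any $ab$-cube, then stop and report failure. Otherwise choose the $ab$-cube with smallest word $p$, and add its words to the set.

\begin{prop}\label{test}
The tableau $\sigma$ is Kempe if and only if this procedure does not fail, the chosen $ab$-cubes are disjoint for each pair $a<b$, and \eqref{balance} holds. In this case the output is $\K_\sigma$.
\end{prop}

\begin{proof}
The backward direction holds by definition. Conversely, suppose that $\sigma$ is Kempe, so that $\K_\sigma$ exists by Theorem \ref{main_kempe}. Assume inductively that all cubes chosen so far belong to $\K_\sigma$, and let $p$ be the next word to be treated. Every word of $\K_\sigma$ other than $\rw{\sigma}$ shares a cube with a smaller word. It follows that each word of $\K_\sigma$ smaller than $p$ has already been added, along with all of its cubes. Hence the missing $ab$-cube of $\K_\sigma$ through $p$ has $p$ as its smallest word, and it is the one we choose. The same argument shows that when the procedure ends, it has produced all of $\K_\sigma$.
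\end{proof}

\section{Kazhdan--Lusztig characterization}\label{sec_KL}

\noindent The goal of this section is to prove Theorem \ref{main_KL}. Apart from Theorem \ref{main_kempe}, the argument is algebraic.

\subsection{The Kazhdan--Lusztig basis of tensor space}
Let $\mathcal{M}$ be the free $\Z[q^{\pm1}]$-module on all words of length $n$ in the letters $1,\dots,m$, and let $\mathcal{L}$ be the $\Z[q]$-span of the words. Write $s_ip$ for the word obtained from $p$ by exchanging $p_i$ and $p_{i+1}$. The Hecke algebra of $S_n$ acts on $\mathcal{M}$ through its Kazhdan--Lusztig generators:
\[
\sU_i\,p:=\begin{cases}s_ip+q\,p,&\text{if }p_i>p_{i+1};\\ s_ip+q^{-1}p,&\text{if }p_i<p_{i+1};\\ 0,&\text{if }p_i=p_{i+1}.\end{cases}
\]
The words of each fixed content span an antispherical module in the sense of \cite[Section 3]{Soe97}. The \boldit{bar involution} is the unique antilinear map (meaning $q\mapsto q^{-1}$) which commutes with the $\sU_i$ and fixes the weakly decreasing words. It sends $p$ to $p$ plus a combination of larger words. For each word $r$ there is a unique bar-invariant element $\KL{r}\in r+q\mathcal{L}$, and $q\mathcal{L}$ contains no nonzero bar-invariant element. The smallest word occurring in $\KL{r}$ is $r$. If $v,w\in S_n^\lambda$ correspond to $p,r$, then $n_{v,w}(q)$ is the coefficient of $p$ in $\KL{r}$.

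We need cubes for arbitrary words. Given a word $p$ and letters $a<b$, match as many $a$'s and $b$'s as possible by reading them as left and right parentheses. Let $Q_{ab}(p)$ be the set of words obtained by interchanging the ends of some of these arcs, and define $[Q_{ab}(p)]\in p+q\mathcal{L}$ by \eqref{cube_vector}. For fixed $a<b$, these vectors form a $\Z[q]$-basis of $\mathcal{L}$. The unmatched $a$'s and $b$'s form a subword $b^ia^j$. We call $(i,j)$ the \boldit{type} of the cube, and we call the cube \boldit{full} if $ij=0$. Permutations of the letters take full cubes to full cubes, and the full cubes of content $\lambda$ are the cubes of Section \ref{sec_intro}.

Let $\sE_a$ be the linear operator which sums over all ways of changing one letter $a+1$ to $a$, with weight $(-q)^x$, where $x$ is the number of $a$'s minus the number of $(a+1)$'s to its left. Let $\sF_a$ similarly change one letter $a$ to $a+1$, where now $x$ is the number of $(a+1)$'s minus the number of $a$'s to its right. We use the following known facts.
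\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} The operators $\sE_a,\sF_a$ make $\mathcal{M}$ the $n$th tensor power of the vector representation of $U_{-q}(\mathfrak{gl}_m)$. They commute with the $\sU_i$ and with the bar involution. Over $\Q(q)$, the highest weight vectors of weight $\lambda$ form an absolutely irreducible module for the Hecke algebra, which has multiplicity one in the weight space $\mathcal{M}_\lambda$ \cite{Jim86,FKK98}.
\item\label{K2} If $m=2$, then $\KL{p}=[Q_{12}(p)]$ for all $p$ \cite{FK97,FKK98}.
\item\label{K3} For each $a$, every $\KL{r}$ is an $\mathbb{N}[q]$-linear combination of the vectors $[Q_{a,a+1}(p)]$.
\end{enumerate}

Fact \ref{K3} comes from Braden's theorem that the hyperbolic localization of an intersection complex is a direct sum of shifted intersection complexes \cite{Bra03}. For Schubert varieties this says that each Kazhdan--Lusztig basis element $\underline H_w$ is an $\mathbb{N}[q]$-combination of products $\underline H_xH_y$, where $x$ lies in a given standard parabolic subgroup $W_I$ and $y$ is minimal in $W_Iy$; see \cite{BB03,GH07}. Take $W_I$ to be the Young subgroup obtained by merging blocks $a$ and $a+1$. By \ref{K2}, the image of $\underline H_xH_y$ in the antispherical module is zero or some $[Q_{a,a+1}(p)]$.

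Write $\sE_a^{(i)}$ and $\sF_a^{(j)}$ for divided powers. Note that $\sE_1$ and $\sF_1$ kill $12+q\cdot21$, so on a cube vector they act only through the unmatched letters. Hence for an $(a,a+1)$-cube $Q$ of type $(i,j)$,
\begin{equation}\label{EF}
\parbox{0.84\textwidth}{\centering $\sE_a^{(i)}[Q]$ is obtained from $[Q]$ by changing every unmatched $a+1$ to $a$,\\ and $\sF_a^{(j)}[Q]$ by changing every unmatched $a$ to $a+1$,}
\end{equation}
while all higher powers kill $[Q]$. In particular, a vector is killed by $\sE_a$ if and only if its expansion involves only cubes with $i=0$, and similarly for $\sF_a$. We let $\pi\in S_m$ act on words letter by letter. The next lemma is a standard property of dual canonical bases, and we include a proof in our conventions.

\begin{lem}\label{extremal_vectors}
Let $r$ be a lattice word. For each $\pi\in S_m$ there is a Kazhdan--Lusztig basis element $B^\pi$ such that
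\[
B^\pi|_{q=1}=\pi(\KL{r}|_{q=1}),\qquad B^\pi|_{q=-1}=\pm\pi(\KL{r}|_{q=-1}),
\]
and for each $a$, the expansion of $B^\pi$ in $(a,a+1)$-cubes involves only full cubes.
\end{lem}

\begin{proof}
Expand $\KL{r}$ in $(a,a+1)$-cubes, and take the largest $i$ such that a cube of some type $(i,j)$ occurs. The cube $Q_{a,a+1}(r)$ has no unmatched $a+1$, and all other coefficients lie in $q\Z[q]$. So if $i>0$, then by \eqref{EF} the vector $\sE_a^{(i)}\KL{r}$ is a nonzero bar-invariant element of $q\mathcal{L}$, which is impossible. Thus $\KL{r}$ is a highest weight vector.

Let $B^\pi$ be the extremal weight vector obtained from $\KL{r}$ by applying maximal divided powers $\sF_a^{(j)}$ along a reduced word for $\pi$. At each step, $\sF_a^{(j)}$ is applied to a vector killed by $\sE_a$, so by \eqref{EF} it replaces each $[Q]$ by $[Q']$, where $Q'$ is obtained from $Q$ by exchanging the letters $a$ and $a+1$. This preserves bar invariance and the property of being congruent to a single word modulo $q\mathcal{L}$. It also gives the two specializations. Finally, for each $a$, an extremal weight vector is killed by $\sE_a$ or by $\sF_a$.
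\end{proof}

We also need the derivative of the bar involution, in the spirit of Carrell and Peterson \cite{Car94}. For $a<b$, let $\Omega_{ab}\,p$ be the sum of all words obtained from $p$ by exchanging an $a$ with a $b$ to its right. Set $\Omega:=\sum_{a<b}\Omega_{ab}$.

\begin{lem}\label{derivative}
If $B\in\mathcal{M}$ is bar-invariant, then $q\frac{dB}{dq}=-\Omega B$ at $q=-1$. For every $ab$-cube $Q$, we have $q\frac{d}{dq}[Q]=-\Omega_{ab}[Q]$ at $q=-1$.
\end{lem}

\begin{proof}
Put $q=-e^h$ and work modulo $h^2$. Then $\sU_i=s_i-1-hD_i$, where $D_i\,p:=\sgn(p_i-p_{i+1})p$. Write $\bar p=(A_0+hA_1)p$. Commutation with $\sU_i$ shows that $A_0$ commutes with $s_i$, so $A_0=1$, and then that $A_1s_i-s_iA_1=-2D_i$. Since $A_1$ kills the weakly decreasing words, these relations determine it. We have $\Omega s_i-s_i\Omega=D_i$, and $\Omega$ kills the weakly decreasing words, so $A_1=-2\Omega$. Now if $B=B_0+hB_1$, then $\bar B=(1-2h\Omega)(B_0-hB_1)$. Hence $\bar B=B$ implies $B_1=-\Omega B_0$. The second statement follows from the first and \ref{K2}, applied to the subword of $a$'s and $b$'s.
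\end{proof}

\subsection{Multiplicity-free basis elements}
Suppose that a set $\K$ of words of content $\lambda$ is partitioned into $ab$-cubes for each $a<b$. For $\pi\in S_m$ and $p\in\K$, set
\[
\rev_\pi(p):=\sum_{\pi(c)>\pi(e)}\kappa_{ce}(p).
\]
Then $\K$ is balanced if and only if
\begin{equation}\label{balance3}
\rev_\pi-\kappa_{ba}\text{ is constant on each $ab$-cube, whenever }\pi(b)=\pi(a)+1.
\end{equation}
Indeed, \eqref{balance} clearly implies \eqref{balance3}. For the converse, compare two orderings of the letters which differ by exchanging adjacent letters $c$ and $e$, or by moving $c$ past the adjacent pair $a,b$. Then use the fact that each $\kappa_\beta+\kappa_{-\beta}$ is constant.

\begin{thm}\label{main_KL}
The component $\SF{\sigma}$ is smooth if and only if $n_{v,w_\sigma}(1)\le1$ for all $v\in S_n^\lambda$. In this case,
\[
\KL{\rw{\sigma}}=\sum_{p\in\K_\sigma}q^{\rev(p)}p.
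\]
\end{thm}

\begin{proof}
($\Rightarrow$) For $\pi\in S_m$, set $A^\pi:=\sum_{p\in\K_\sigma}q^{\rev_\pi(p)}\pi(p)$, and let $A:=A^{\mathrm{id}}$. By Proposition \ref{smooth_to_kempe} we have $A\in\rw{\sigma}+q\mathcal{L}$, so it suffices to show that $A$ is bar-invariant.

Suppose that $a<b$, $\pi(a)=j$, and $\pi(b)=j+1$, and let $\pi'$ be obtained from $\pi$ by exchanging the values $j$ and $j+1$. By \eqref{balance3}, there are integers $c(Q)$ such that
\[
A^\pi=\sum_Qq^{c(Q)}[\pi(Q)]\qquad\text{and}\qquad A^{\pi'}=\sum_Qq^{c(Q)}[\pi'(Q)],
\]
where $Q$ runs over the $ab$-cubes of $\K_\sigma$. By \eqref{EF}, we get $\sE_jA^\pi=0$ and $A^{\pi'}=\sF_j^{(\lambda_a-\lambda_b)}A^\pi$. Hence $A$ is a highest weight vector. Moreover, if $\pi_0$ is the longest element of $S_m$, then $A^{\pi_0}=\sF A$ for some product $\sF$ of divided powers.

Let $\iota$ be the antilinear map sending each word $p$ to $\pi_0(p)$. It commutes with the $\sU_i$. Since $\rev+\rev_{\pi_0}=d$, we have $\iota(A^{\pi_0})=q^{-d}A$. Thus $B\mapsto\overline{\iota(\sF B)}$ is a linear endomorphism of $\mathcal{M}_\lambda$ which commutes with the Hecke algebra and sends $A$ to $q^d\bar A$. By \ref{K1} it acts on highest weight vectors by a scalar, so $\bar A$ is a scalar multiple of $A$. The smallest word $\rw{\sigma}$ has coefficient $1$ in both, so $\bar A=A$.

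($\Leftarrow$) Let $\K$ be the set of words occurring in $\KL{\rw{\sigma}}$. We will make $\K$ a Kempe system, which suffices by Theorem \ref{main_kempe}. By hypothesis and \ref{K3}, the elements of Lemma \ref{extremal_vectors} have the form
\[
B^\pi=\sum_{p\in\K}q^{k_\pi(p)}\pi(p)
\]
for some exponents $k_\pi(p)$. Given $a<b$, choose $\pi$ with $\pi(b)=\pi(a)+1$. By \ref{K3} and Lemma \ref{extremal_vectors}, we have
\begin{equation}\label{partition}
B^\pi=\sum_Qq^{c(Q)}[\pi(Q)],
\end{equation}
where $Q$ runs over a partition of $\K$ into $ab$-cubes. This partition does not depend on $\pi$, since cube vectors are linearly independent at $q=1$. We use these partitions to define $\kappa_{ce}$ and $\rev_\pi$.

Now let $\pi$ be arbitrary, and let $c,e$ be letters with $\pi(c)>\pi(e)$. By \eqref{partition} and Lemma \ref{extremal_vectors}, $B^\pi|_{q=-1}$ is a sum of the vectors $\pm[\pi(Q)]_{-1}$, where $Q$ runs over the cubes of $\K$ for the pair $\{c,e\}$. So by the second statement of Lemma \ref{derivative}, applying $-\Omega_{\pi(e)\pi(c)}$ to $B^\pi|_{q=-1}$ multiplies the coefficient of $\pi(p)$ by $\kappa_{ce}(p)$. Summing over $c,e$ and using the first statement, we obtain $k_\pi=\rev_\pi$. Then \eqref{partition} implies \eqref{balance3}, so $\K$ is balanced.
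\end{proof}

\section{Cohomology classes and open problems}\label{sec_classes}

\noindent We conclude by reading off the topology of a smooth component from its Kempe system.

\begin{cor}\label{classes}
Let $\sigma$ be a Kempe tableau. Then the Poincar\'e polynomial of $\SF{\sigma}$ is $\sum_{p\in\K_\sigma}t^{2\rev(p)}$, we have
\begin{equation}\label{springer_KL}
\loc(\SF{\sigma})=\KL{\rw{\sigma}}|_{q=-1},
\end{equation}
and the coefficient of $[X_w]$ in $[\SF{\sigma}]$ is given by \eqref{schubert}.
\end{cor}

\begin{proof}
By Proposition \ref{smooth_to_kempe}, $T_p\SF{\sigma}$ has $\rev(p)$ positive weights, so the first statement follows from the Bia\l ynicki-Birula decomposition. The product of all the tangent weights is $(-1)^{\rev(p)}D$, which together with Theorem \ref{main_KL} gives \eqref{springer_KL}. Finally, the coefficient of $[X_w]$ is $\int_{\SF{\sigma}}\mathfrak{S}_w(x_1,\dots,x_n)$, where $x_i=-c_1(F_i/F_{i-1})$ restricts to $-\eps_{p_{n+1-i}}$ at $p$. We apply the localization formula and set $\eps_a=-a$.
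\end{proof}

\begin{eg}
Let $\rw{\sigma}=1213$, as in Example \ref{eg_intro}. The words
\[
1213,\quad1231,\quad1312,\quad2113,\quad1321,\quad2131,\quad3112,\quad3121
\]
have $0,1,1,1,2,2,2,3$ reversed arcs, so the Poincar\'e polynomial is $(1+t^2)^3$. For $\mathfrak{S}_{3142}=x_1^2(x_2+x_3)$, formula \eqref{schubert} gives
\[
\tfrac12(27-5-16-18+5+4+8-3)=1.
\]
This agrees with \cite{KP25}, where this component is identified with a Richardson variety whose class is $\mathfrak{S}_{1324}\mathfrak{S}_{1423}=[X_{3142}]$.
\end{eg}

\begin{rmk}
Kazhdan and Lusztig \cite{KL80} conjectured that in type $A$ the classes of the components of $\SF{\lambda}$ form the Kazhdan--Lusztig basis of the Specht module. Williamson \cite{Wil15} showed that this fails in general. By \eqref{springer_KL}, the two basis vectors do agree whenever the component is smooth.
\end{rmk}

The Kempe system of a smooth component has as many words as the Euler characteristic, which can be exponentially large in $n$. For Schubert varieties, pattern avoidance gives a much faster test, and we do not have an analogue of it.

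\begin{prob}
Can Kempe tableaux be recognized in polynomial time? Is there a recursive description of them, like the one for Richardson tableaux in \cite[Section 3]{KP25}?
\end{prob}

\begin{prob}
Find a version of \eqref{schubert} without signs, extending \cite{ST25,ST26} to all Kempe tableaux.
\end{prob}

\end{document}
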